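\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathptmx}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{es}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
\newtheorem{nota}[equation]{Notation}
\newcommand{\der}{\operatorname{D}^{\operatorname{b}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\Ddim}{\operatorname{Ddim}}
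\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\begin{center}
{\LARGE\textbf{Minifolds and short resolutions of the diagonal}}
\par\vspace{1ex}
\hfill Claude. Autonomous unpublished manuscript
\end{center}
\tableofcontents
\par\vspace{4ex}
\noindent{\large\textbf{Abstract}}\hspace{2ex} We prove that a smooth projective variety of dimension $n$ with a full exceptional sequence of length $n+1$ is Fano. More generally, if the diagonal can be built from external products with $n$ cones, then the anticanonical class is big, and in characteristic zero the variety is of Fano type.
\par\vspace{2ex}
\noindent{\large\textbf{Keywords}}\hspace{2ex} exceptional sequences; t-structures; diagonal dimension; Hochschild homology; Fano varieties.

\phantomsection
\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

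Varieties with a full exceptional sequence are believed to be very special, but it is difficult to extract geometry from such a sequence. On a smooth projective variety of dimension $n$, a full exceptional sequence has at least $n+1$ members. Following \cite{gkms}, the variety is called a \emph{minifold} when this minimum is attained. Projective spaces and quadrics of odd dimension are the basic examples. Over $\mathbb{C}$, the following results are known.

\par\vspace{1ex}\noindent
\textbf{Theorem -- Bondal-Polishchuk-Positselski.} \cite{bp,pos} \textit{Let $X$ be a minifold of dimension $n$, with full exceptional sequence $\langle E_0,\dots,E_n\rangle$. If the sequence consists of sheaves, or if it is strong, then $X$ is Fano.}

\par\vspace{1ex}\noindent
\textbf{Theorem -- Galkin-Katzarkov-Mellit-Shinder.} \cite{gkms} \textit{The minifolds of dimension $2$ and $3$ are $\PP^2$, $\PP^3$, the quadric threefold and the Fano threefolds $V_5$ and $V_{22}$. The only Fano minifold of dimension $4$ is $\PP^4$.}

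\par\vspace{1ex}\noindent
Is every minifold Fano? A positive answer is expected in \cite{gkms}. To our knowledge, the question has remained open from dimension $4$ on. The obstacle is that the members of the sequence may be arbitrary complexes, with morphisms of any degree between them. We answer the question in every dimension and characteristic.

\par\vspace{1ex}\noindent
\textbf{\ref{cor:mini}. Corollary.} Every minifold over an algebraically closed field is Fano. In particular, $\PP^4$ is the only complex minifold of dimension $4$.
\par\vspace{1ex}

The sequence is used only to resolve the diagonal. The \emph{diagonal dimension} $\Ddim X$ of Ballard and Favero \cite{bf} counts the cones needed to obtain $\cO_\Delta$, up to direct summands, from external products of complexes. It lies between $n$ and $2n$; see \cite{el,lp} for its general properties. It equals $n$ for minifolds and for toric varieties \cite{fh,hhl}, while Olander proved that it equals $2$ for curves of positive genus \cite{ola}. In higher dimension, the restrictions we are aware of concern resolutions coming from a tilting object whose endomorphism algebra has global dimension $n$ \cite{bf,chan,tom}. Our main result makes no assumption on the resolution.

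\par\vspace{1ex}\noindent
\textbf{\ref{thm:main}. Theorem.} Let $X$ be a smooth projective variety over an algebraically closed field $k$ such that $\Ddim X=\dim X$. Then $-K_X$ is big. If $k$ has characteristic zero, then $X$ is of Fano type.
\par\vspace{1ex}

The starting point is Lorenzin's gluing of t-structures \cite[Section 2]{lor}. There, a compatibility condition allows one to exchange factors in a product of subcategories, and the result is a heart of the form $\mathcal{A}_m*\mathcal{A}_{m-1}[1]*\dots*\mathcal{A}_1[m-1]$. We perform the same exchanges on a resolution of the diagonal. When there are only $n$ cones, everything outside the analogue of this heart can be discarded, and a complex of external products of sheaves is left. This complex exhibits the tautological form on the total space of $\omega_X$ as a trace, and positivity follows.

\par\vspace{1ex}\noindent\hrulefill\par\vspace{1ex}\noindent
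Section 1 collects what we need about the diagonal dimension. The reduction to sheaves is carried out in Section 2. Section 3 concerns traces in Hochschild homology, and in Section 4 we compute the trace attached to a short resolution. The main theorem is proved in Section 5. Appendix A shows that a converse holds for globally $F$-regular varieties, but not for complex Fano varieties.

\section{Preliminaries on the diagonal dimension}
We begin with the definition of the diagonal dimension and the examples to which our result applies.

\begin{nota}
The field $k$ is algebraically closed, and $X$ is a smooth connected projective $k$-variety of dimension $n\ge1$. Its canonical bundle is $\omega$, and $\Delta:X\to X\times X$ is the diagonal. Functors between derived categories are derived; in particular, $A^\vee$ is the derived dual of $A$. Subcategories are full, additive and closed under isomorphisms.
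\end{nota}

\begin{defn}
For subcategories $\mathcal{X},\mathcal{Y}$ of a triangulated category, $\mathcal{X}*\mathcal{Y}$ consists of the objects $C$ fitting in a distinguished triangle $A\to C\to B\to A[1]$ with $A\in\mathcal{X}$ and $B\in\mathcal{Y}$. By \cite[Lemma 1.3.10]{bbd}, no brackets are needed in iterated products. We write $\mathcal{X}^{*m}$ for the product of $m$ copies of $\mathcal{X}$.
\end{defn}

\begin{defn}
Let $\cB\subset\der(X\times X)$ consist of the finite direct sums of objects $A\boxtimes B$ with $A,B\in\der(X)$. The \emph{diagonal dimension} $\Ddim X$ is the least $d$ such that $\cO_\Delta$ is a direct summand of an object of $\cB^{*(d+1)}$.
\end{defn}

\begin{rem}\label{rem:bounds}
In \cite{bf}, direct summands may be taken after each cone. This gives the same number, since the complementary summands can be carried along to the end. The Rouquier dimension of $\der(X)$ satisfies $n\le\dim\der(X)\le\Ddim X\le2n$; see \cite[Section 7]{rou} and \cite[Section 2]{bf}.
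\end{rem}

\begin{es}\label{es:short}
We have $\Ddim X=n$ in the following cases.
\begin{enumerate}
\item $X$ has a full exceptional sequence made of $n+1$ consecutive blocks of mutually orthogonal objects; for instance, $X$ is a minifold. Indeed, the subcategories $\der(X)\boxtimes E_i$ form a semiorthogonal decomposition of $\der(X\times X)$ \cite{kuz}. Those coming from the same block are orthogonal, so every object lies in $\cB^{*(n+1)}$.
\item $X$ has a tilting object $T$ such that $\End(T)$ has global dimension $n$. Under the equivalence defined by $T^\vee\boxtimes T$, the object $\cO_\Delta$ corresponds to the diagonal bimodule, which has projective dimension $n$ \cite{bf}.
\end{enumerate}
\end{es}

From now on, $\cP_X\subset\cB$ consists of the finite direct sums of objects $A^\vee\boxtimes B$, where $A$ and $B$ are coherent \emph{sheaves}.

\begin{lem}\label{lem:P}
The following statements hold.
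\begin{enumerate}
\item $\Hom(\cP_X,\cP_X[j])=0$ and $\Hom(\cP_X,\cO_\Delta[j])=0$ for $j<0$.
\item $\Hom(\cO_\Delta,\cP_X[j])=0$ for $j<n$.
\item Every object of $\cB$ lies in $\cP_X[b]*\cP_X[b-1]*\dots*\cP_X[a]$ for some $a\le b$.
\end{enumerate}
\end{lem}
\begin{proof}
The K\"unneth formula and adjunction give
\begin{equation}\label{eq:kun}
\begin{split}
\RHom(A^\vee\boxtimes B,A'^\vee\boxtimes B')&=\RHom(A',A)\otimes_k\RHom(B,B'),\\
\RHom(A^\vee\boxtimes B,\cO_\Delta)&=\RHom(B,A),
\end{split}
\end{equation}
which proves item 1. By Serre duality on $X\times X$, the space $\Hom(\cO_\Delta,A^\vee\boxtimes B[j])$ is dual to $\Ext^{2n-j}(B,A\otimes\omega^2)$. For sheaves this vanishes when $2n-j>n$, which is item 2.

For item 3, it suffices to treat $G^\vee\boxtimes H$, where $G$ and $H$ are bounded complexes of coherent sheaves. Let $I$ be a bounded injective resolution of $\cO_X$. The complex $\mathcal{H}om(G,I)$ represents $G^\vee$. Its subcomplexes $\mathcal{H}om(G/\tau_{<s}G,I)$ form a decreasing filtration whose $s$-th graded piece represents $\mathcal{H}^s(G)^\vee[s]$. Likewise, the subcomplexes $\tau_{\le-t}H$ form a decreasing filtration whose $t$-th graded piece represents $\mathcal{H}^{-t}(H)[t]$. The external product of quasi-coherent sheaves is exact in each variable. Hence the $j$-th graded piece of the product filtration represents
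\[
\bigoplus_{s+t=j}\big(\mathcal{H}^s(G)^\vee\boxtimes\mathcal{H}^{-t}(H)\big)[j]\in\cP_X[j].\qedhere
\]
\end{proof}

\section{Compatibility and reduction to sheaves}
This section adapts the argument of \cite[Section 2]{lor} to filtrations that need not come from a semiorthogonal decomposition. The outcome is Corollary \ref{cor:sheaves}, which replaces arbitrary complexes by a single sheaf.

\begin{lem}\label{lem:star}
Let $\mathcal{X},\mathcal{Y},\mathcal{Z}$ be subcategories of a triangulated category.
\begin{enumerate}
\item If $\Hom(\mathcal{Y},\mathcal{X}[1])=0$, then $\mathcal{X}*\mathcal{Y}\subset\mathcal{Y}*\mathcal{X}$.
\item Let $D$ be a direct summand of an object of $\mathcal{X}*\mathcal{Y}*\mathcal{Z}$. If $\Hom(\mathcal{X},D)=0=\Hom(D,\mathcal{Z})$, then $D$ is a direct summand of an object of $\mathcal{Y}$.
\end{enumerate}
\end{lem}
\begin{proof}
In item 1, the triangles defining $\mathcal{X}*\mathcal{Y}$ split. For item 2, let $D\to C\to D$ compose to the identity, and choose triangles $C'\to C\to Z$ and $A\to C'\to Y$ with $A\in\mathcal{X}$, $Y\in\mathcal{Y}$, $Z\in\mathcal{Z}$. The map $D\to C$ lifts to $C'$, and the composite $C'\to C\to D$ factors through $Y$. Thus the identity of $D$ factors through $Y$.
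\end{proof}

\begin{thm}\label{thm:exchange}
Let $\cP$ be a subcategory of a triangulated category and let $D$ be an object. Assume that
\[
\Hom(\cP,\cP[j])=0=\Hom(\cP,D[j])\ \text{ for }j<0,\qquad\Hom(D,\cP[j])=0\ \text{ for }j<n.
\]
Set $\mathcal{C}=\cP[b]*\cP[b-1]*\dots*\cP[a]$. If $D$ is a direct summand of an object of $\mathcal{C}^{*(n+1)}$, then it is a direct summand of an object of
\[
\cP*\cP[1]*\dots*\cP[n].
\]
\end{thm}
\begin{proof}
We may assume $a\le0$ and $b\ge n$. Number the copies of $\mathcal{C}$ from left to right by $i=0,\dots,n$. Label by $(i,j)$ the factor $\cP[j]$ in the $i$-th copy, and call $j-i$ its \emph{weight}.

Whenever a factor $(i,j)$ stands immediately to the left of a factor $(i',j')$ of strictly greater weight, we exchange the two. No pair is exchanged twice, so $(i,j)$ was to the left of $(i',j')$ from the start. Within one copy of $\mathcal{C}$ the weights decrease, so $i'\ge i+1$. Together with $j'-i'\ge j-i+1$, this gives $j'\ge j+2$, and therefore
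\[
\Hom(\cP[j'],\cP[j][1])=0.
\]
By Lemma \ref{lem:star}, each exchange can only enlarge the product.

When the process stops, the factors are ordered by decreasing weight, and those of equal weight are still ordered by increasing $i$. Hence
\[
\mathcal{C}^{*(n+1)}\subset\mathcal{X}*\big(\cP*\cP[1]*\dots*\cP[n]\big)*\mathcal{Z},
\]
where $\mathcal{X}$ collects the factors of positive weight and $\mathcal{Z}$ those of negative weight. A factor of $\mathcal{X}$ has $j>i\ge0$, so $\Hom(\mathcal{X},D)=0$. A factor of $\mathcal{Z}$ has $j<i\le n$, so $\Hom(D,\mathcal{Z})=0$. Item 2 of Lemma \ref{lem:star} completes the proof.
\end{proof}

\begin{rem}
The weight $j-i$ is the one used in Deligne's d\'ecalage and in Beilinson's t-structure on a filtered category \cite[Appendix A]{bei}. The bound on the number of cones is needed only to discard $\mathcal{Z}$.
\end{rem}

\begin{cor}\label{cor:sheaves}
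Assume $\Ddim X=n$. Then there are a coherent sheaf $E$ and distinguished triangles
\[
C_{i-1}\to C_i\to P_i[i]\to C_{i-1}[1],\qquad i=0,\dots,n,
\]
such that $C_{-1}=0$, each $P_i$ is a finite direct sum of copies of $E^\vee\boxtimes E$, and $\cO_\Delta$ is a direct summand of $C_n$.
\end{cor}
\begin{proof}
Lemma \ref{lem:P} and Theorem \ref{thm:exchange} give such triangles with $P_i\in\cP_X$. Let $E$ be the direct sum of all the sheaves occurring in the $P_i$. Choose $P_i'$ such that $P_i\oplus P_i'$ is a sum of copies of $E^\vee\boxtimes E$, and replace $C_i$ by $C_i\oplus\bigoplus_{h\le i}P_h'[h]$.
\end{proof}

\section{Traces}
To exploit Corollary \ref{cor:sheaves}, we need to know which differential forms can be traces of Hochschild classes of a matrix algebra. Our reference is \cite{lod}. Hochschild homology and differential forms are taken over $k$.

Let $O$ be a localization of a smooth commutative $k$-algebra. Since $k$ is perfect, examples are the finitely generated field extensions of $k$ and the discrete valuation rings essentially of finite type over $k$. We use the following classical facts.
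\begin{description}
\item[h1] Antisymmetrization is an isomorphism $\Omega^j_O\cong\HH_j(O)$. It is natural in $O$, and it is $O$-linear for the action on the first tensor factor of a chain \cite[Sections 1.3 and 3.4]{lod}.
\item[h2] The chain map
\begin{equation}\label{eq:trace}
a^0\otimes\dots\otimes a^j\longmapsto\sum_{i_0,\dots,i_j}a^0_{i_0i_1}\otimes a^1_{i_1i_2}\otimes\dots\otimes a^j_{i_ji_0}
\end{equation}
induces an isomorphism $\tr:\HH_j(M_r(O))\to\HH_j(O)$, which is invariant under conjugation \cite[Section 1.2]{lod}.
\item[h3] Connes' operator $\HH_j\to\HH_{j+1}$ commutes with algebra homomorphisms and with $\tr$. Under h1, it is the exterior derivative \cite[Sections 2.2 and 2.3]{lod}.
\end{description}
For a $k$-subalgebra $A\subset M_r(O)$, we also write $\tr$ for the resulting map $\HH_j(A)\to\Omega^j_O$. If $R\subset O$ is a subring, $RA$ denotes the $R$-span of $A$.

\begin{lem}\label{lem:trace}
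Let $L$ be a finitely generated field extension of $k$ and let $A\subset M_r(L)$ be a $k$-subalgebra.
\begin{enumerate}
\item Let $k\subset F\subset L$ be a subfield with $\dim_FFA<\infty$. Then $\tr:\HH_j(A)\to\Omega^j_L$ is zero for $j>\operatorname{trdeg}_kF$.
\item Let $W$ be a discrete valuation ring essentially of finite type over $k$, with fraction field $L$. If $WA$ is a finite $W$-module, then the image of $\tr$ is contained in $\Omega^j_W$.
\end{enumerate}
\end{lem}
\begin{proof}
1. Choose a basis of $L^r$ adapted to a composition series of $L^r$ as an $LA$-module. The elements of $FA$ are then block triangular. In a nonzero term of \eqref{eq:trace} all indices belong to the same block, so $\tr$ is the sum of the traces of the diagonal blocks. The radical of $FA$ spans a nilpotent ideal of $LA$, hence acts as zero on each diagonal block. Thus $\tr$ factors through the Hochschild homology of the semisimple quotient of $FA$.

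Let $S$ be a simple factor of this quotient, with centre $F'$, and put $\delta=\operatorname{trdeg}_kF=\operatorname{trdeg}_kF'$. The kernel of $F'\otimes_kF'\to F'$ is locally generated by a regular sequence of length $\delta$. So the bimodule $F'$ has a projective resolution of length $\delta$. Applying $S\otimes_{F'}-\otimes_{F'}S$ gives a projective resolution of length $\delta$ of the $S$-bimodule $S\otimes_{F'}S$. As $S$ is separable over $F'$, it is a direct summand of this bimodule. Therefore $\HH_j(S)=0$ for $j>\delta$.

2. The $W$-module $WA\cdot W^r\subset L^r$ is finitely generated and contains $W^r$, so it is free of rank $r$. It is stable under $A$. Hence $A$ is conjugate to a subalgebra of $M_r(W)$, and we conclude by h1 and h2.
\end{proof}

The finiteness assumptions above will come from the next result. It applies to subalgebras of $M_r(L)$ because they satisfy a standard polynomial identity.

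\begin{thm}[Shirshov]\label{thm:shirshov}
\emph{\cite{shi}.} Let $A$ be a $k$-algebra satisfying a polynomial identity and generated by finitely many elements. There are an integer $h$ and a finite set $\Sigma$ of words in the generators such that $A$ is spanned by the products $w_1^{e_1}\cdots w_h^{e_h}$ with $w_i\in\Sigma$ and $e_i\ge0$.
\end{thm}

\section{The tautological form}
Here we translate the splitting of Corollary \ref{cor:sheaves} into an identity between differential forms on the total space of $\omega$.

\begin{nota}
Let $L$ be the function field of the total space of $\omega$. It contains the anticanonical ring $\bigoplus_{m\ge0}H^0(X,\omega^{-m})$. If $\theta$ is a nonzero rational $n$-form on $X$ and $t=\theta^{-1}$ is the dual section of $\omega^{-1}$, then $L=k(X)(t)$. The \emph{tautological form}
\[
\eta=t\,\theta\in\Omega^n_L
\]
does not depend on $\theta$. Note that $d\eta=dt\wedge\theta$ is nonzero.
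\end{nota}

\begin{prop}\label{prop:eta}
Assume $\Ddim X=n$. Then there are a $k$-subalgebra $A\subset M_r(L)$ and a finitely generated graded $k$-subalgebra $R$ of the anticanonical ring such that:
\begin{enumerate}
\item $\eta$ is in the image of $\tr:\HH_n(A)\to\Omega^n_L$;
\item $RA$ is a finite $R$-module.
\end{enumerate}
\end{prop}
\begin{proof}
We keep the notation of Corollary \ref{cor:sheaves}, and fix $\sigma:\cO_\Delta\to C_n$ and $\rho:C_n\to\cO_\Delta$ with $\rho\sigma=\operatorname{id}$. The proof has three parts: we construct a Hochschild class, compute its trace, and then define $A$ and $R$.

\emph{The class.} The composites $P_i[i]\to C_{i-1}[1]\to P_{i-1}[i]$ define maps $d_i:P_i\to P_{i-1}$. Let $\varepsilon$ be the composite of $P_0=C_0\to C_n$ with $\rho$. Consecutive maps of a triangle compose to zero, so
\begin{equation}\label{eq:complex}
P_n\xrightarrow{d_n}\dots\xrightarrow{d_1}P_0\xrightarrow{\varepsilon}\cO_\Delta
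\end{equation}
is a complex. By h1, the lowest cohomology sheaf of $\Delta^*\cO_\Delta$ is $\omega$, in degree $-n$. Let $e:\omega\to\Delta^*P_n$ be the shift of the composite
\[
\omega[n]\longrightarrow\Delta^*\cO_\Delta\xrightarrow{\Delta^*\sigma}\Delta^*C_n\longrightarrow\Delta^*P_n[n].
\]
It satisfies $\Delta^*(d_n)\circ e=0$.

Put $P=E^\vee\boxtimes E$, $\Lambda=\End(E)$ and $N=\Hom(E\otimes\omega,E)$. By \eqref{eq:kun}, $\End(P)$ is the enveloping algebra $\Lambda^{\mathrm e}$. Moreover, $\Hom(P,\cO_\Delta)$ is the diagonal bimodule $\Lambda$, with $1$ corresponding to evaluation. Applying $\Hom(P,-)$ to \eqref{eq:complex}, we obtain a complex $Q_\bullet$ of free $\Lambda$-bimodules with an augmentation to $\Lambda$. Since $\Hom(\omega,\Delta^*P)=N$, we have
\[
\Hom(\omega,\Delta^*P_i)=Q_i\otimes_{\Lambda^{\mathrm e}}N,
\]
and $e$ is an $n$-cycle of $Q_\bullet\otimes_{\Lambda^{\mathrm e}}N$. Choose a map of augmented complexes from $Q_\bullet$ to the bar resolution of $\Lambda$. It sends $e$ to a class $z\in\HH_n(\Lambda,N)$.

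\emph{Its trace.} Let $U=\operatorname{Spec}O$ be a nonempty affine open subset on which $E$ is free, say $V=\Gamma(U,E)\cong O^r$, and on which $\omega$ has a generator $\theta$. Restriction to $U$ and evaluation at $\theta$ give maps $\Lambda\to M_r(O)$ and $N\to M_r(O)$. We claim that the image of $z$ in $\HH_n(M_r(O))$ has trace $\pm\theta$.

Let $Q'_\bullet\to\Lambda$ be any augmented complex of free bimodules. Then $Q'_\bullet\otimes_{\Lambda^{\mathrm e}}(V^\vee\otimes_kV)$ is a complex of free $O^{\mathrm e}$-modules, augmented to $O$ by evaluation. Comparing it with a free resolution of $O$ and applying $-\otimes_{O^{\mathrm e}}O$, we obtain the second arrow in
\begin{equation}\label{eq:compare}
H_n(Q'_\bullet\otimes_{\Lambda^{\mathrm e}}N)\longrightarrow H_n(Q'_\bullet\otimes_{\Lambda^{\mathrm e}}M_r(O))\longrightarrow\operatorname{Tor}_n^{O^{\mathrm e}}(O,O)=\Omega^n_O.
\end{equation}
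These maps are compatible with morphisms of augmented complexes. When $Q'_\bullet$ is the bar resolution of $\Lambda$, a comparison map to the bar resolution of $O$ is
\[
\lambda\otimes a^1\otimes\dots\otimes a^j\otimes v\longmapsto\sum_{i_0,\dots,i_j}\lambda_{i_0}\otimes a^1_{i_0i_1}\otimes\dots\otimes a^j_{i_{j-1}i_j}\otimes v_{i_j},
\]
where $\lambda\in V^\vee$ and $v\in V$. In this case \eqref{eq:compare} is induced by \eqref{eq:trace}. Consequently, the trace of $z$ is the image of $e$ under \eqref{eq:compare} for $Q'_\bullet=Q_\bullet$.

For this choice, the complex of free $O^{\mathrm e}$-modules is the restriction of \eqref{eq:complex} to $U\times U$. In the derived category of $O^{\mathrm e}$, every morphism out of a bounded complex of free modules is a chain map. By induction on $i$, the restriction of $C_i$ is therefore represented by the restriction of $P_i\to\dots\to P_0$, with differentials $\pm d_j$. Under this identification, $\rho$ is the chain map $\varepsilon$, and $C_n\to P_n[n]$ is the projection to the leftmost term. Hence $e(\theta)$ is the cycle representing $H^{-n}(\Delta^*\sigma)(\theta)$. Its image under the second arrow of \eqref{eq:compare} is $\pm H^{-n}(\Delta^*(\rho\sigma))(\theta)=\pm\theta$. This proves the claim, and shows that $r>0$.

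\emph{The algebras.} Let $t=\theta^{-1}$. Send $a\in\Lambda$ to its matrix, and $\nu\in N$ to $t$ times its matrix. Let $A\subset M_r(L)$ be the $k$-algebra generated by the images of bases of $\Lambda$ and $N$. Then $z$ defines a class in $\HH_n(A)$. Each term of a cycle representing $z$ has exactly one factor from $N$, the first one. By the claim and h1, the trace of this class is $\pm t\theta=\pm\eta$. This is item 1.

The spaces $\Lambda$ and $N$ are finite-dimensional, so Theorem \ref{thm:shirshov} provides a finite set of words $\Sigma$. Let $R\subset L$ be the $k$-algebra generated by the coefficients of their characteristic polynomials. By the Cayley-Hamilton theorem, $RA$ is spanned over $R$ by the products $w_1^{e_1}\cdots w_h^{e_h}$ with all $e_i<r$. This is item 2.

Finally, a word with $m$ letters from $N$ is the generic fibre of a morphism $E\to E\otimes\omega^{-m}$. This morphism descends to the torsion-free quotient of $E$, which is locally free outside a closed subset of codimension at least $2$. So the $i$-th coefficient of its characteristic polynomial belongs to $H^0(X,\omega^{-mi})$. Thus $R$ is a finitely generated graded subalgebra of the anticanonical ring.
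\end{proof}

\section{Varieties of minimal diagonal dimension}
We can now prove the main theorem. Each of its two assertions comes from one item of Lemma \ref{lem:trace}.

\begin{defn}
In characteristic zero, $X$ is \emph{of Fano type} if there is an effective $\mathbb{Q}$-divisor $\Gamma$ such that $(X,\Gamma)$ is Kawamata log terminal (klt) and $-(K_X+\Gamma)$ is ample.
\end{defn}

\begin{thm}\label{thm:main}
Let $X$ be a smooth projective variety over an algebraically closed field $k$ such that $\Ddim X=\dim X$. Then $-K_X$ is big. If $k$ has characteristic zero, then $X$ is of Fano type.
\end{thm}
\begin{proof}
Let $A$ and $R$ be as in Proposition \ref{prop:eta}, and let $F$ be the fraction field of $R$. Then $FA$ is finite-dimensional over $F$. By h3, the nonzero form $d\eta$ lies in the image of $\tr:\HH_{n+1}(A)\to\Omega^{n+1}_L$. Item 1 of Lemma \ref{lem:trace} forces $\operatorname{trdeg}_kF\ge n+1$. So the anticanonical ring has transcendence degree $n+1$, which means that $-K_X$ is big.

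Suppose now that $k$ has characteristic zero. Let $m\ge2$ be a common multiple of the positive degrees in a finite set of homogeneous generators of $R$. Then $R_m\neq0$, and $R$ is integral over $k[R_m]$. Take a log resolution $\mu:Y\to X$ of the linear system $|R_m|\subset|-mK_X|$, and write
\[
\mu^*|R_m|=|M|+\sum_ib_iD_i,\qquad K_Y=\mu^*K_X+\sum_ia_iD_i.
\]
Here $|M|$ is a linear system without base points, and $\sum_iD_i$ has simple normal crossings. We claim that
\begin{equation}\label{eq:klt}
b_i<m(a_i+1)\qquad\text{for all }i.
\end{equation}

Fix $i$ and drop it from the notation. Choose $y,y_2,\dots,y_n\in\cO_{Y,D}$ such that $y$ is a uniformizer and their differentials form a basis of $\Omega^1_{\cO_{Y,D}}$. Let $\theta$ generate $\omega$ at the generic point of $\mu(D)$, and let $t=\theta^{-1}$. Then
\[
\theta=g\,y^a\,dy\wedge dy_2\wedge\dots\wedge dy_n
\]
for a unit $g$. Every element of $R_m$ has the form $fy^bt^m$ with $f\in\cO_{Y,D}$.

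Adjoin to $L$ an element $u$ with $u^m=y$, and put $s=u^bt$. The ring $O'=\cO_{Y,D}[u]$ is a discrete valuation ring with uniformizer $u$. So is the localization $W=O'[s]_{(u)}$, whose fraction field is $L(u)$. Since $fy^bt^m=fs^m$, we have $R_m\subset W$. As $W$ is integrally closed, it contains $R$, and so $WA$ is finite over $W$. Item 2 of Lemma \ref{lem:trace}, applied to $L(u)$, gives $\eta\in\Omega^n_W$. On the other hand, $\Omega^1_W$ is free with basis $du,dy_2,\dots,dy_n,ds$, and
\[
\eta=m\,g\,s\,u^{m(a+1)-1-b}\,du\wedge dy_2\wedge\dots\wedge dy_n.
\]
The element $mgs$ is a unit of $W$, so the exponent of $u$ is nonnegative. This is \eqref{eq:klt}.

Let $G$ be a general member of $|R_m|$, so that $\mu^*G=H+\sum_ib_iD_i$ with $H\in|M|$. By Bertini's theorem, $H+\sum_iD_i$ has simple normal crossings. Setting $\Gamma=G/m$, we have $K_X+\Gamma\sim_{\mathbb{Q}}0$ and
\[
\mu^*(K_X+\Gamma)=K_Y+\frac1mH+\sum_i\Big(\frac{b_i}m-a_i\Big)D_i.
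\]
The coefficients of $H$ and of the $D_i$ are less than $1$, so $(X,\Gamma)$ is klt. Since $\Gamma$ is big, we can write $\Gamma\sim_{\mathbb{Q}}\Gamma_1+\Gamma_2$ with $\Gamma_1$ ample and $\Gamma_2$ effective. For a small rational $c>0$, put $\Gamma'=(1-c)\Gamma+c\Gamma_2$. Then $(X,\Gamma')$ is klt, and $-(K_X+\Gamma')\sim_{\mathbb{Q}}c\Gamma_1$ is ample.
\end{proof}

\begin{cor}\label{cor:mini}
Every minifold over an algebraically closed field is Fano. In particular, $\PP^4$ is the only complex minifold of dimension $4$.
\end{cor}
\begin{proof}
Let $X$ be a minifold. By Example \ref{es:short} and Theorem \ref{thm:main}, $-K_X$ is big. The Chern character identifies $K_0(X)_{\mathbb{Q}}\cong\mathbb{Q}^{n+1}$ with $\bigoplus_{i=0}^n\operatorname{CH}^i(X)_{\mathbb{Q}}$. Each summand is nonzero, as it contains a power of an ample class. Hence $X$ has Picard rank $1$, and every big divisor on $X$ is ample. The last assertion follows from the theorem of \cite{gkms} recalled in the introduction.
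\end{proof}

\begin{cor}
Let $X$ be a complex variety of dimension $n$ which has a full exceptional sequence made of $n+1$ blocks, or a tilting object whose endomorphism algebra has global dimension $n$. Then $X$ is of Fano type. In particular, it is rationally connected and its Cox ring is finitely generated.
\end{cor}
\begin{proof}
Combine Example \ref{es:short} and Theorem \ref{thm:main}. Varieties of Fano type have the last two properties by \cite{zhang} and \cite{bchm}.
\end{proof}

\begin{es}
Let $X$ be the blow-up of $\PP^2$ at $9$ or more general points. Then $-K_X$ is not big: for $9$ points it is nef of square zero, and bigness is preserved by birational pushforward. Therefore $\Ddim X>2$. The objects $\cO,\cO(1),\cO(2)$ and the structure sheaves of the exceptional curves form a full exceptional sequence with four blocks, so $\Ddim X=3$.
\end{es}

\begin{rem}
Theorem \ref{thm:main} is close in spirit to the result of Stafford and Van den Bergh \cite{svdb} that, in characteristic zero, the centre of a homologically homogeneous algebra has rational singularities. It says nothing about the individual members of an exceptional sequence. In particular, we do not claim that on a minifold they must be shifts of sheaves.
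\end{rem}

\appendix
\section{On the converse implication}
The purpose of this appendix is to test the sharpness of Theorem \ref{thm:main}. In positive characteristic, $X$ is \emph{globally $F$-regular} if, for every effective divisor $D$, the map $\cO_X\to F^e_*\cO_X(D)$ splits for some power $F^e$ of the Frobenius morphism. By \cite{ss}, the general reductions to positive characteristic of a variety of Fano type have this property. The next proof is inspired by the use of Frobenius pushforwards in \cite{fh,hhl,bilmp}.

\begin{prop}\label{prop:freg}
If $X$ is globally $F$-regular, then $\Ddim X=n$.
\end{prop}
\begin{proof}
Resolve $\cO_\Delta$ by finite sums of external products of line bundles, and keep the first $n+1$ terms. This gives a triangle $C\to\cO_\Delta\to Q[n+1]\to C[1]$, where $C\in\cB^{*(n+1)}$ and $Q$ is a sheaf. Let $H$ be an effective ample divisor. Since $\Delta^!=\Delta^*\otimes\omega^{-1}[-n]$, we have
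\[
\varinjlim_j\Hom(\Delta_*\cO_X(-jH),Q[n+1])=H^1(X\setminus H,\Delta^*Q\otimes\omega^{-1}).
\]
This group is zero, because $X\setminus H$ is affine and $\Delta^*Q$ has no cohomology in positive degrees. So for some $D=jH$, the map $\Delta_*\cO_X(-D)\to\cO_\Delta$ lifts to $C$. After twisting, $\cO_\Delta\to\Delta_*\cO_X(D)$ factors through an object $C'\in\cB^{*(n+1)}$.

Choose $e$ such that $\cO_X\to F^e_*\cO_X(D)$ splits. We regard $F^e$ as a $k$-morphism by twisting the $k$-structure of its source; this does not change the scheme $X\times X$, its projections or its diagonal. The split monomorphism $\cO_\Delta\to\Delta_*F^e_*\cO_X(D)$ then factors through $(F^e\times F^e)_*C'$. This object lies in $\cB^{*(n+1)}$ by the K\"unneth formula.
\end{proof}

By Remark \ref{rem:bounds}, the Rouquier dimension of $\der(X)$ is then $n$ as well, as conjectured by Orlov \cite{orl}. Over $\mathbb{C}$, the analogue of Proposition \ref{prop:freg} is false.

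\begin{prop}\label{prop:quintic}
There is a complex Fano fivefold $Y$ with $\Ddim Y\ge6$.
\end{prop}
\begin{proof}
Let $X\subset\PP^4\subset\PP^5$ be a quintic threefold whose coefficients are algebraically independent over $\mathbb{Q}$. Let $Y$ be the blow-up of $\PP^5$ along $X$, with hyperplane class $H$ and exceptional divisor $D$. The linear system $|5H-D|$ is free and ample over $\PP^5$, so $-K_Y=H+(5H-D)$ is ample. By the blow-up formula \cite{orlbl}, there is a fully faithful Fourier-Mukai functor $\der(X)\to\der(Y)$. Convolution with its kernel on one side, and with the kernel of its adjoint on the other, preserves external products and sends $\cO_{\Delta_Y}$ to $\cO_{\Delta_X}$. Hence $\Ddim Y\ge\Ddim X$, and it suffices to prove $\Ddim X\ge6$.

The product $H^1(X,T_X)^{\otimes3}\to H^3(X,\wedge^3T_X)$ is, up to a nonzero scalar, multiplication from degree $5$ to degree $15$ in the Jacobian ring \cite[Chapter 6]{voi}. So there is a class $\kappa\in H^1(X,T_X)$ with $\kappa^3\ne0$. It corresponds to a first-order change of the coefficients, and this change is induced by a derivation $\partial$ of $\mathbb{C}$. Thus $\kappa$ is the Kodaira-Spencer class of the base change $X_\epsilon$ of $X$ along $1+\epsilon\partial:\mathbb{C}\to\mathbb{C}[\epsilon]/(\epsilon^2)$. Let $q:X_\epsilon\to X$ be the projection.

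By \cite{ht}, the obstruction $\ob_C:C\to C[2]$ to extending $C\in\der(X\times X)$ to $X\times X_\epsilon$ is the product of the Atiyah class of $C$ with the Kodaira-Spencer class. In particular, it is natural in $C$. Every object of $\cB$ extends, by pulling back the second factors along $q$. By the K\"unneth formula, so does every morphism in $\cB$. Hence $\ob$ vanishes on $\cB*\cB$. By naturality and the long exact sequences of a triangle, $\ob^3$ vanishes on $(\cB*\cB)^{*3}=\cB^{*6}$ and on the direct summands of its objects.

For $C=\cO_\Delta$, the obstruction is the image of $\pm\kappa$ under the Hochschild-Kostant-Rosenberg isomorphism. This isomorphism becomes multiplicative after twisting by the square root of the Todd class \cite{cvdb}, and the twist fixes $\kappa$ because $c_1(X)=0$. Therefore $\ob_{\cO_\Delta}^3\ne0$, and $\Ddim X\ge6$.
\end{proof}

\begin{rem}
The general reductions of $Y$ to positive characteristic have diagonal dimension $5$, by \cite{ss} and Proposition \ref{prop:freg}. So the diagonal dimension can drop under specialization. The upper semicontinuity expected by Elagin and Lunts \cite[Section 1]{el} therefore fails over bases of mixed characteristic.
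\end{rem}

\phantomsection
\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}
\bibitem{bf} M. Ballard and D. Favero. Hochschild dimensions of tilting objects. \emph{Int. Math. Res. Not.} (2012). arXiv:0905.1444.
\bibitem{bilmp} M. Ballard, S. Iyengar, P. Lank, A. Mukhopadhyay and J. Pollitz. High Frobenius pushforwards generate the bounded derived category. Preprint, 2023.
\bibitem{bei} A. Beilinson. On the derived category of perverse sheaves. In: Lecture Notes in Math. 1289. Springer, 1987.
\bibitem{bbd} A. Beilinson, J. Bernstein and P. Deligne. Faisceaux pervers. \emph{Ast\'erisque} 100 (1982).
\bibitem{bchm} C. Birkar, P. Cascini, C. Hacon and J. McKernan. Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.} 23 (2010).
\bibitem{bp} A. Bondal and A. Polishchuk. Homological properties of associative algebras: the method of helices. \emph{Russian Acad. Sci. Izv. Math.} 42 (1994).
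\bibitem{cvdb} D. Calaque and M. Van den Bergh. Hochschild cohomology and Atiyah classes. \emph{Adv. Math.} 224 (2010).
\bibitem{chan} D. Chan. 2-hereditary algebras and almost Fano weighted surfaces. \emph{J. Algebra} 478 (2017).
\bibitem{el} A. Elagin and V. Lunts. Three notions of dimension for triangulated categories. \emph{J. Algebra} 569 (2021). arXiv:1901.09461.
\bibitem{fh} D. Favero and J. Huang. Rouquier dimension is Krull dimension for normal toric varieties. \emph{Eur. J. Math.} 9 (2023).
\bibitem{gkms} S. Galkin, L. Katzarkov, A. Mellit and E. Shinder. Minifolds and phantoms. arXiv:1305.4549.
\bibitem{hhl} A. Hanlon, J. Hicks and O. Lazarev. Resolutions of toric subvarieties by line bundles and applications. \emph{Forum Math. Pi} 12 (2024).
\bibitem{ht} D. Huybrechts and R. Thomas. Deformation-obstruction theory for complexes via Atiyah and Kodaira-Spencer classes. \emph{Math. Ann.} 346 (2010).
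\bibitem{kuz} A. Kuznetsov. Base change for semiorthogonal decompositions. \emph{Compos. Math.} 147 (2011).
\bibitem{lp} P. Lank and F. Peng. Remarks on diagonal dimension for algebraic stacks. arXiv:2605.13416.
\bibitem{lod} J.-L. Loday. \emph{Cyclic Homology}. 2nd ed. Springer, 1998.
\bibitem{lor} A. Lorenzin. Compatibility of t-structures in a semiorthogonal decomposition. arXiv preprint, November 2020.
\bibitem{ola} N. Olander. The diagonal dimension of curves. arXiv preprint.
\bibitem{orlbl} D. Orlov. Projective bundles, monoidal transformations, and derived categories of coherent sheaves. \emph{Russian Acad. Sci. Izv. Math.} 41 (1993).
\bibitem{orl} D. Orlov. Remarks on generators and dimensions of triangulated categories. \emph{Mosc. Math. J.} 9 (2009).
\bibitem{pos} L. Positselski. All strictly exceptional collections in $D^b_{\mathrm{coh}}(\PP^m)$ consist of vector bundles. Preprint, 1995.
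\bibitem{rou} R. Rouquier. Dimensions of triangulated categories. \emph{J. K-Theory} 1 (2008).
\bibitem{ss} K. Schwede and K. Smith. Globally $F$-regular and log Fano varieties. \emph{Adv. Math.} 224 (2010).
\bibitem{shi} A. I. Shirshov. On rings with identity relations. \emph{Mat. Sb.} 43 (1957).
\bibitem{svdb} J. T. Stafford and M. Van den Bergh. Noncommutative resolutions and rational singularities. \emph{Michigan Math. J.} 57 (2008).
\bibitem{tom} R. Tomonaga. Weak del Pezzo surfaces are characterized by the existence of 2-tilting bundles. Preprint, 2025.
\bibitem{voi} C. Voisin. \emph{Hodge Theory and Complex Algebraic Geometry II}. Cambridge University Press, 2003.
\bibitem{zhang} Q. Zhang. Rational connectedness of log $\mathbb{Q}$-Fano varieties. \emph{J. Reine Angew. Math.} 590 (2006).
\end{thebibliography}
\end{document}
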